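# The Γ-limit of a smectic liquid crystal model in the periodic setting

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the full Γ-limit, as $\varepsilon\to0$, of the periodic 2D smectic energy
$$\mathcal E_\varepsilon(w)=\frac12\int_{\mathbb T^2}\frac1\varepsilon\Big(|\partial_1|^{-1}\big(\partial_2w-\partial_1\tfrac12w^2\big)\Big)^2+\varepsilon(\partial_1w)^2\,dx .$$
The limit is the total variation of one entropy production for Burgers equation, and it equals a cubic jump energy on a rectifiable set. No $BV$ or $L^\infty$ assumption is made. We also prove that sequences of bounded energy are bounded in $L^5$ and precompact in $L^p$ for $p<5$, and that this range is optimal. The Γ-convergence extends to the non-periodic model on bounded convex domains.

## 1. Introduction

The subject of this paper is the energy
$$\mathcal E_\varepsilon(w)=\frac12\int_{\mathbb T^2}\frac1\varepsilon\big(|\partial_1|^{-1}\eta_w\big)^2+\varepsilon(\partial_1w)^2\,dx,\qquad \eta_w=\partial_2w-\partial_1\tfrac12w^2. \tag{1.1}$$
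Here $w\in L^2(\mathbb T^2)$ has vanishing mean in $x_1$, and $|\partial_1|^{-1}$ is the Fourier multiplier $|k_1|^{-1}$. We set $\mathcal E_\varepsilon=+\infty$ on the rest of $L^1(\mathbb T^2)$. Under the substitution $w=\partial_1u$, this is the periodic counterpart of
$$E_\varepsilon(u)=\frac12\int_\Omega\frac1\varepsilon\Big(\partial_2u-\frac12(\partial_1u)^2\Big)^2+\varepsilon(\partial_{11}u)^2\,dx, \tag{1.2}$$
which measures the compression and bending of smectic layers with displacement $u$.

Novack and Yan [15] proved that sequences with bounded energy (1.1) are precompact in $L^p$ for $p<10/3$. Using the entropy $\Sigma(w)=(-w^3/3,\,w^2/2)$, they obtained the asymptotic lower bound
$$\int_{J_w}\frac{|w^+-w^-|^3}{12\sqrt{1+\frac14(w^++w^-)^2}}\,d\mathcal H^1 \tag{1.3}$$
for limits $w\in BV\cap L^\infty$. For (1.2) with $\nabla u\in BV\cap L^\infty$, they matched this bound in [14] by a construction in the spirit of [4, 16]. Beyond $BV$, Marconi [13] proved that entropy production concentrates on curves for *bounded* solutions of Burgers equation *all* of whose entropy productions are measures; see also [2]. Two obstacles to Γ-convergence are singled out in [15, Remark 3.5]: recovery sequences outside $BV\cap L^\infty$, and concentration for unbounded solutions.

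We remove both. Our main result, Theorem 4.2, states that $\mathcal E_\varepsilon$ Γ-converges in $L^p(\mathbb T^2)$, for every $1\le p\le5$, to
$$\mathcal E_0(w)=\begin{cases}|\operatorname{div}\Sigma(w)|(\mathbb T^2)&w\in\mathcal A_0,\\+\infty&\text{otherwise.}\end{cases}$$
Here $\mathcal A_0$ consists of all $w\in L^4(\mathbb T^2)$ with vanishing mean in $x_1$ such that $\eta_w=0$ and $\operatorname{div}\Sigma(w)$ is a measure. We also prove the following.

- The exponent $10/3$ can be replaced by the optimal exponent $5$ (Theorem 2.4).
- On all of $\mathcal A_0$, $\mathcal E_0$ equals (1.3). This follows from a local concentration theorem for Burgers equation that needs neither boundedness nor more than one entropy (Theorem 4.4).
- The energy (1.2) Γ-converges to the corresponding limit on bounded convex domains (Theorem 4.5).

The difficulty with the upper bound also appears in related problems. For the viscous control cost of a scalar conservation law, the upper bound of [3] is the relaxation of the expected functional from a special class of solutions. The rate function for TASEP in [17] is likewise a relaxation from elementary solutions. For the Aviles–Giga functional, which we do not treat, see the account in [11].

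Our proof uses the Hamilton–Jacobi equation for $u$. From every point we construct a backward curve along which the failure of the Hopf–Lax formula is controlled by the entropy produced on that same curve. We keep finitely many such curves, replace them by polygons, and solve a linear heat equation with sources along the polygons. The Cole–Hopf transform of the solution is the recovery sequence. The remaining jumps never have to be located.

Several ingredients come from earlier work. Testing the entropy production against a truncation of $u$ is an idea of De Lellis, Otto and Westdickenberg [8], made quantitative by Lamy and Otto [12]. Generalized characteristics for bounded finite-entropy solutions were built by another method in [5]. Networks of $H^1$ paths with a $3/2$-power cost describe large deviations of the directed landscape [6, 7], and that picture guided our construction. The $\operatorname{sech}^2$ potentials come from the weak noise theory of the KPZ equation [9]. The $L^5$ bound uses an interaction identity of the type in [10].

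Compactness is treated in Section 2. Section 3 contains the lower bound and the construction of the curves. The upper bound and its consequences are in Section 4.

## 2. Compactness of sequences with bounded energy

### 2.1. Preliminaries

From now on we use the coordinates $t=-x_2$, $x=x_1$, and write points as $p=(t,x)$. If $\mathcal E_\varepsilon(w)<\infty$, there is a unique $f\in L^2(\mathbb T^2)$ with vanishing mean in $x$ such that
$$w_t+(w^2/2)_x=f_x .$$
In terms of $f$,
$$\mathcal E_\varepsilon(w)=\int_{\mathbb T^2}e_\varepsilon\ \ge\ \|f\|_2\|w_x\|_2,\qquad e_\varepsilon=\frac{f^2}{2\varepsilon}+\frac\varepsilon2w_x^2. \tag{2.1}$$
We need two results of Novack and Yan.

**Lemma 2.1** ([15, Lemma 2.6 and Proposition 2.9]). *There is a universal constant $C$ such that*
$$\int_{\mathbb T^2}|w(t,x+h)-w(t,x)|^3\le Ch\,\mathcal E_\varepsilon(w),\qquad0<h\le1. \tag{2.2}$$
*If $\varepsilon_n$ and $\mathcal E_{\varepsilon_n}(w_n)$ are bounded, then $\{w_n\}$ is precompact in $L^2(\mathbb T^2)$.*

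Averaging (2.2) over $h$ gives $\|w\|_3^3\le C\mathcal E_\varepsilon(w)$.

An *entropy pair* is a pair $(\Phi,\Psi)$ with $\Phi\in C^2(\mathbb R)$, $\Phi''$ bounded, and $\Psi'(v)=v\Phi'(v)$.

**Lemma 2.2.** *Let $\mathcal E_\varepsilon(w)<\infty$ and $M=\operatorname{ess\,sup}_t\int_0^1w^2\,dx$. Then*
$$M\le C\big(\mathcal E_\varepsilon(w)^{2/3}+\mathcal E_\varepsilon(w)\big),\qquad\|w\|_6^3\le2M\|w_x\|_2. \tag{2.3}$$
*The mollifications of $w$ converge to $w$ in $L^6$ and in energy. For every entropy pair,*
$$\Phi(w)_t+\big(\Psi(w)-\Phi'(w)f\big)_x=-\Phi''(w)fw_x. \tag{2.4}$$

*Proof.* Since $\|w(t)\|_\infty\le\|w_x(t)\|_2$, we have $ww_x\in L^1_tL^2_x$. Mollify $w_t=f_x-ww_x$ in $x$ and multiply by the mollified function. The corresponding supremum $M'$ is finite and satisfies
$$M'\le\|w\|_2^2+2\|f\|_2\|w_x\|_2+2\sqrt{M'}\,\|ww_x\|_{L^1L^2}.$$
Hence $M<\infty$. The inequality $\|w(t)\|_\infty^2\le2\|w(t)\|_2\|w_x(t)\|_2$ now gives the second bound in (2.3).

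In particular $w^2\in L^2$, so under mollification in both variables the associated $f$ and $w_x$ converge in $L^2$. Thus (2.4) follows from the smooth case. Taking $\Phi(v)=v^2/2$ in (2.4) gives $M\le\|w\|_2^2+2\mathcal E_\varepsilon(w)$, which implies the first bound. ∎

### 2.2. The $L^5$ estimate

**Lemma 2.3.** *Let $w$ be smooth with vanishing mean in $x$. For $K\in2^{\mathbb Z}$ and $A_K=\{|w|>K/2\}$,*
$$\int_{\{|w|\ge K\}}|w|^5\le CM\Big(\|w_x\|_2\|f\|_{L^2(A_K)}+\int_{A_K}|w|^3\Big). \tag{2.5}$$

*Proof.* Suppose that $\partial_ta_i+\partial_xb_i=s_i$ on $\mathbb T^2$ for $i=1,2$. Let $S$ be the periodic function with $S'=\delta_0-1$ and $|S|\le1/2$. Differentiating $\iint S(x-y)a_1(t,x)a_2(t,y)\,dx\,dy$ in $t$ and integrating over a period gives
$$\Big|\int_{\mathbb T^2}b_1a_2-a_1b_2\Big|\le\sum_{i\ne j}\big(\|b_i\|_1+\|s_i\|_1\big)\sup_t\|a_j(t)\|_1. \tag{2.6}$$

Fix $\chi\in C_c^\infty(\{1/2<|v|<4\})$ with $\chi=1$ on $\{1\le|v|\le2\}$. For $k\in2^{\mathbb Z}$, set
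$$g_1(v)=k^2v\chi(v/k),\qquad g_2(v)=k^3\chi(v/k),\qquad\Phi_i=g_i',\qquad\Psi_i=vg_i'-g_i .$$
These entropy pairs are supported in $\{k/2<|v|<4k\}$, and
$$|\Phi_i|\le Cv^2,\quad|\Phi_i'|\le C|v|,\quad|\Phi_i''|\le C,\quad|\Psi_i|\le C|v|^3,\quad\Psi_1\Phi_2-\Phi_1\Psi_2=k^5\chi(v/k)^2 .$$
Applying (2.6) to the two identities (2.4), we obtain
$$\int_{\{k\le|w|\le2k\}}|w|^5\le C\int_{\{k/2<|w|<4k\}}|w|^3|f|+M\big(|w|^3+|wf|+|fw_x|\big).$$
Sum over $k\ge K$, and use the Cauchy–Schwarz inequality, (2.3), and $\|w\|_2\le\|w_x\|_2$. ∎

**Theorem 2.4.** *There is a universal constant $C$ such that, for all $\varepsilon>0$,*
$$\|w\|_{L^5(\mathbb T^2)}^5\le C\big(\mathcal E_\varepsilon(w)^{5/3}+\mathcal E_\varepsilon(w)^2\big). \tag{2.7}$$
*If $\varepsilon_n\to0$ and $\mathcal E_{\varepsilon_n}(w_n)$ is bounded, then $\{w_n\}$ is precompact in $L^p$ for all $p<5$. Such a sequence need not be precompact in $L^5$, nor bounded in any $L^p$ with $p>5$.*

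*Proof.* Let $K\to0$ in (2.5) and use Lemma 2.2 to obtain (2.7). Precompactness follows from Lemma 2.1 by interpolation.

For the last claim, take $0\ne U\in C_c^\infty((0,1)^2)$. Set $\varepsilon_n=1/n$ and $w_n=nU_x(n^3t,n^2x)$ on the unit square. By scaling,
$$\mathcal E_{\varepsilon_n}(w_n)\le\frac12\int(U_t+U_x^2/2)^2+U_{xx}^2,\qquad\|w_n\|_p^p=n^{p-5}\|U_x\|_p^p .$$
Since $w_n\to0$ a.e., the claim follows. ∎

### 2.3. Local compactness

Let $O\subset\mathbb R^2$ be open. For $u\in H^1_{\rm loc}(O)$ with $w=u_x\in L^4_{\rm loc}(O)$, we now write
$$f=u_t+\frac{w^2}2,\qquad F=\Big(\frac{w^2}2,\ \frac{w^3}3-wf\Big),\qquad m=\operatorname{div}_{t,x}F .$$
By Poincaré's inequality, the mean oscillation of $u$ on a rectangle with sides $r^2$ in $t$ and $r$ in $x$ is at most $C(r^{1/2}\|u_t\|_2+r^{1/4}\|w\|_4)$. By Campanato's criterion, $u$ is locally Hölder continuous, with a modulus controlled by these norms.

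We have $F\in L^2_{\rm loc}\times L^{4/3}_{\rm loc}$. If a field in this class has a measure as its divergence, mollification allows us to test it against any $\psi\in C_c(O)$ with $\psi_t\in L^2$ and $\psi_x\in L^4$.

Let $\mathcal S(O)$ be the class of such $u$ for which $f=0$ and $m$ is a locally finite signed measure. For $u\in\mathcal S(O)$ we denote $m$ by
$$\mu=\mu_u=(w^2/2)_t+(w^3/3)_x,$$
with Jordan decomposition $\mu=\mu^+-\mu^-$. In the original coordinates, $\mu=-\operatorname{div}\Sigma(w)$.

If instead $u_{xx}\in L^2_{\rm loc}$, then $m=-fw_x$, again by mollification. With $e_\varepsilon$ as in (2.1) and $L_\varepsilon u=u_t+\frac12u_x^2-\varepsilon u_{xx}$, completing the square gives
$$e_\varepsilon=\frac{(L_\varepsilon u)^2}{2\varepsilon}-m,\qquad|m|\le e_\varepsilon,\qquad m\le\frac{(L_\varepsilon u)^2}{4\varepsilon}. \tag{2.8}$$

**Lemma 2.5.** *Let $u_n$ be as above and locally uniformly bounded in $O$. Assume one of the following:*

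(a) *$u_n\in\mathcal S(O)$, and the measures $\mu_{u_n}^+$ are locally uniformly bounded;*

(b) *$\partial_{xx}u_n\in L^2_{\rm loc}$, $\varepsilon_n\to0$, and $\varepsilon_n^{-1}(L_{\varepsilon_n}u_n)^2$ is bounded in $L^1_{\rm loc}$.*

*Then a subsequence converges locally uniformly and in $H^1_{\rm loc}$ to some $u\in\mathcal S(O)$. Along it, $w_n\to w$ in $L^4_{\rm loc}$ and $m_n\rightharpoonup\mu_u$ as measures.*

*Proof.* In both cases $m_n^+$ is locally bounded. Let $0\le\chi\le1$ be a cutoff, and choose a constant $A$ with $A\ge1+|u_n|$ on its support. Test $m_n$ with $\chi^4(A-u_n)$. Since $F\cdot\nabla u=w^4/12-w^2f/2$,
$$\frac1{12}\int\chi^4w_n^4+\int\chi^4\,dm_n^-\le C+C\int\chi^4w_n^2|f_n|+\chi^3\big(w_n^2+|w_n|^3+|w_nf_n|\big).$$
Young's inequality yields
$$\int\chi^4w_n^4+\int\chi^4\,dm_n^-\le C+C\int\chi^4f_n^2 .$$
In case (a), $f_n=0$. In case (b), (2.8) gives $f_n^2\le(L_{\varepsilon_n}u_n)^2+2\varepsilon_nm_n^-$, and the last term can be absorbed. Thus, locally, $w_n$ is bounded in $L^4$, $|m_n|$ is bounded, and $f_n\to0$ in $L^2$. By the Hölder bound, a subsequence of $u_n$ converges locally uniformly.

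Next,
$$(F_n-F_k)\cdot\nabla(u_n-u_k)=\tfrac1{12}(w_n-w_k)^4+O\big((|f_n|+|f_k|)(w_n^2+w_k^2)\big).$$
Testing $m_n-m_k$ with $\chi(u_n-u_k)$ therefore shows that $w_n$ is Cauchy in $L^4_{\rm loc}$. The other assertions follow. ∎

## 3. Lower bound

### 3.1. The limiting functional

For an entropy pair, write $\mu_\Phi=\Phi(w)_t+\Psi(w)_x$. Once (2.7) is available, the entropy argument of [15] applies to every limit.

**Theorem 3.1.** *Let $\varepsilon_n\to0$, $w_n\to w$ in $L^1(\mathbb T^2)$, and $\sup_n\mathcal E_{\varepsilon_n}(w_n)<\infty$. Then $w\in\mathcal A_0\cap L^5$, and for every entropy pair*
$$|\mu_\Phi|(\mathbb T^2)\le\liminf_{n\to\infty}\int_{\mathbb T^2}|\Phi''(w_n)|\,e_{\varepsilon_n}. \tag{3.1}$$
*In particular, $\mathcal E_0(w)\le\liminf_n\mathcal E_{\varepsilon_n}(w_n)$.*

*Proof.* By (2.7), $w\in L^5$ and $w_n\to w$ in $L^4$. Also $f_n\to0$ in $L^2$. Hence $\eta_w=0$, and the left side of (2.4) converges to $\mu_\Phi$ in distributions. The right side is bounded in absolute value by $|\Phi''(w_n)|e_{\varepsilon_n}$. ∎

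### 3.2. Properties of limiting functions

Fix $u\in\mathcal S(O)$ and let $w=u_x$. We say that $p\in J_w$ if there are numbers $w^+\ne w^-$ and a unit vector $\nu$ such that, as $r\to0$, $w(p+r\,\cdot)$ converges in $L^4(B_1)$ to the function equal to $w^\pm$ on $\{\pm y\cdot\nu>0\}$. For bounded $w$ this is the usual jump set.

The blow-up at $p\in J_w$ solves Burgers equation. We may therefore choose the orientation so that $\nu=(-\sigma,1)/\sqrt{1+\sigma^2}$, where $\sigma=(w^++w^-)/2$. The entropy production of the blow-up is $\theta\,\mathcal H^1\llcorner\nu^\perp$, with
$$\theta=\frac{(w^+-w^-)^3}{12\sqrt{1+\frac14(w^++w^-)^2}} .$$
Hence $\liminf_{r\to0}\mu^\pm(B_r(p))/2r\ge\max\{\pm\theta(p),0\}$.

We use the following density theorem [1, Theorem 2.56]: if a positive Radon measure has upper $1$-density at least $a$ on a Borel set $B$, then it dominates $a\mathcal H^1\llcorner B$. It gives
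$$j^\pm:=\max\{\pm\theta,0\}\,\mathcal H^1\llcorner J_w\ \le\ \mu^\pm. \tag{3.2}$$

For $q=(s,y)$ and $p=(t,x)$ with $s<t$, define
$$d(q,p)=\frac{(x-y)^2}{2(t-s)},\qquad\ell(q,p)=u(q)+d(q,p)-u(p).$$
By Jensen's inequality, the mollifications of $u$ satisfy $u_t+u_x^2/2\le0$. Integrating along a segment and passing to the limit gives
$$\ell(q,p)\ge0\qquad\text{whenever }[q,p]\subset O. \tag{3.3}$$

If $z$ is a smooth solution of $z_t+zz_x=0$ and $v=w-z$, expanding the products gives
$$\Big(\frac{v^2}2\Big)_t+\Big(\frac{zv^2}2+\frac{v^3}3\Big)_x=\mu-z_x\frac{v^2}2. \tag{3.4}$$

Finally, the class $\mathcal S$ has two symmetries. The Galilean change $u\mapsto u(t,x+\sigma t)-\sigma x-\sigma^2t/2$ transports $\mu$ and $\ell$ unchanged. The reflection $u\mapsto-u(-t,-x)$ exchanges $\mu^+$ with $\mu^-$, and $j^+$ with $j^-$.

### 3.3. Characteristics

We first bound the error in one step of the Hopf–Lax formula. For $p=(t,x)$, let $R_\tau(p)=(t-\tau,t)\times(x-\sqrt\tau,x+\sqrt\tau)$.

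**Lemma 3.2.** *There is a universal constant $C_0$ with the following property. Let $K\subset O$ be compact. For all small $\tau$ and all $p=(t,x)\in K$, there is $q=(t-\tau,y)$ with $|y-x|\le\sqrt\tau$ such that*
$$\ell(q,p)\le C_0\,\tau^{1/3}\mu^+(R_\tau(p))^{2/3}.$$

*Proof.* Take $\tau$ so small, uniformly in $p\in K$, that $R=R_\tau(p)\Subset O$ and $|u-u(p)|\le1/8$ on $R$. Normalize so that $p=0$ and $u(p)=0$. For $-\tau\le s<0$, set
$$g(s,y)=\ell((s,y),p)=u(s,y)+\frac{y^2}{2|s|},\qquad\lambda(s)=\min_{|y|\le\sqrt\tau}g(s,y).$$
Then $0\le\lambda(s)\le u(s,0)\le1/8$, and $\lambda(s)\to0$ as $s\to0$. On the sides $|y|=\sqrt\tau$ we have $g\ge3/8$. With $z=y/s$ and $v=w-z$,
$$g_y=v,\qquad g_s=-zv-v^2/2 .$$

Fix $s_0\in[-\tau,0)$ and $a<\lambda(s_0)$. On $[s_0,s_0/2]\times[-\sqrt\tau,\sqrt\tau]$, let $h=(a-g)_+$ and $H=\max h$. The function $h$ vanishes near $s=s_0$ and near $|y|=\sqrt\tau$. Put
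$$P(s)=\int h^2\,dy,\qquad N(s)=\int hv^2\,dy .$$
An integration by parts gives $P'=P/s+N\le N$. Testing (3.4) with $h$ times a function of $s$ gives, in distributions,
$$N'=2\int h\,\mu(s,dy)+\frac N{|s|}-\frac16\int_{\{h>0\}}v^4\,dy,$$
where the first integral denotes the time marginal of $h\mu$. Thus $(|s|N)'\le2|s|\int h\,\mu^+(s,dy)$. Consequently,
$$N\le4H\mu^+(R),\qquad P\le2|s_0|H\mu^+(R).$$
For a.e. $s$,
$$\max_yh^{5/2}\le\frac54\int h^{3/2}|v|\,dy\le\frac54\sqrt{NP}\le4|s_0|^{1/2}H\mu^+(R).$$
By continuity, $H^{3/2}\le4|s_0|^{1/2}\mu^+(R)$. Since $H\ge a-\lambda(s_0/2)$, letting $a\uparrow\lambda(s_0)$ yields
$$\lambda(s_0)-\lambda(s_0/2)\le|s_0|^{1/3}\big(4\mu^+(R)\big)^{2/3}.$$
Summing over $s_0=-2^{-k}\tau$, $k\ge0$, gives the required bound on $\lambda(-\tau)$. ∎

We call a curve $\Gamma(t)=(t,\gamma(t))$ in $O$, defined on a compact interval, a *characteristic* if $\gamma\in H^1$, $u\circ\Gamma$ is absolutely continuous, and the function $\rho=\frac12\dot\gamma^2-(u\circ\Gamma)'$ satisfies
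$$0\le\int_I\rho\,dt\le C_0|I|^{1/3}\mu^+(\Gamma(I))^{2/3}\qquad\text{for all closed subintervals }I. \tag{3.5}$$

**Lemma 3.3.** *Let $O'\Subset O$ be open and $p=(t_0,x_0)\in O'$. There is a characteristic on an interval $[s,t_0]$ with $\Gamma(t_0)=p$, $\Gamma((s,t_0])\subset O'$ and $\Gamma(s)\in\partial O'$.*

*Proof.* Starting from $p_0=p$, apply Lemma 3.2 repeatedly to obtain $p_1,p_2,\dots$, until the first point outside $O'$. Let $\Gamma_\tau=(t,\gamma_\tau)$ be the polygon through these points. The rectangles $R_\tau(p_k)$ are disjoint. So for grid times $a<b$, Hölder's inequality gives
$$\int_a^b\frac{\dot\gamma_\tau^2}2\,dt-\big[u\circ\Gamma_\tau\big]_a^b=\sum_k\ell(p_{k+1},p_k)\le C_0(b-a)^{1/3}\mu^+\Big(\bigcup_kR_\tau(p_k)\Big)^{2/3},$$
where $k$ runs over the steps between $a$ and $b$.

Hence the functions $\gamma_\tau$, extended by constants to a common interval, are bounded in $H^1$. Along a subsequence $\tau\to0$ they converge uniformly and weakly in $H^1$, and their initial times converge. The limit $\Gamma$ joins $\partial O'$ to $p$ inside $\overline{O'}$.

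Given $I=[a,b]$, choose grid times tending to $a$ and $b$. The corresponding rectangles eventually lie in any given neighborhood of $\Gamma(I)$. Therefore
$$\Lambda(I):=\int_a^b\frac{\dot\gamma^2}2\,dt-\big[u\circ\Gamma\big]_a^b\le C_0|I|^{1/3}\mu^+(\Gamma(I))^{2/3}.$$
The function $\Lambda$ is additive, and it is nonnegative by (3.3) applied on short intervals. For disjoint closed intervals $I_i$, Hölder's inequality gives
$$\sum_i\Lambda(I_i)\le C_0\Big(\sum_i|I_i|\Big)^{1/3}\mu^+(\overline{O'})^{2/3}.$$
Thus $u\circ\Gamma$ is absolutely continuous and (3.5) holds. Finally, cut $\Gamma$ at its last time on $\partial O'$. ∎

The constant $C_0$ is not sharp. We recover the sharp constant by a blow-up.

**Lemma 3.4.** *Let $\Gamma$ be a characteristic. For a.e. $t$ with $\rho(t)>0$, the point $\Gamma(t)$ belongs to $J_w$, with $w^\pm=\dot\gamma\pm\sqrt{2\rho}$. Consequently, for $t_1<t_2$ and $\tau=t_2-t_1$,*
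$$\frac23\,\tau\Big(\frac{2\ell(\Gamma(t_1),\Gamma(t_2))}\tau\Big)^{3/2}\le j^+\big(\Gamma((t_1,t_2])\big). \tag{3.6}$$

*Proof.* Let $\pi$ be the time marginal of $\mu\llcorner\Gamma$. Almost every $t_0$ has the following properties:

- $\gamma$ and $u\circ\Gamma$ are differentiable at $t_0$, and $t_0$ is a Lebesgue point of $\rho$;
- $|\pi-\theta_0\,dt|((t_0-r,t_0+r))=o(r)$ for some $\theta_0\in\mathbb R$;
- $|\mu|(B_r(\Gamma(t_0))\setminus\Gamma)=o(r)$.

The last property follows from the density theorem, applied to the restriction of $|\mu|$ to $O\setminus\Gamma$.

Fix such a $t_0$ with $b=\sqrt{2\rho(t_0)}>0$. By (3.5), $\theta_0>0$. After a translation and a Galilean change, which preserves $\rho$, we may assume $t_0=0$ and $\gamma(0)=\dot\gamma(0)=u(0)=0$.

Let $u_r(p)=u(rp)/r$. The curves $\Gamma_r(t)=\Gamma(rt)/r$ converge locally uniformly to $(t,0)$, and $u_r(\Gamma_r(t))\to-b^2t/2$ locally uniformly. Comparing $(t,x)$ with $\Gamma_r(t\pm1)$ through (3.3) shows that $u_r$ is locally uniformly bounded. The measures $\mu_{u_r}$ are locally bounded and converge to $\theta_0\mathcal H^1\llcorner\{x=0\}$.

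By Lemma 2.5(a), every sequence $r\to0$ has a subsequence along which $u_r\to U\in\mathcal S(\mathbb R^2)$, with convergence of the $x$-derivatives in $L^4_{\rm loc}$. The limit satisfies
$$U(t,0)=-b^2t/2,\qquad\mu_U=\theta_0\mathcal H^1\llcorner\{x=0\}.$$
Put $W=U+b^2t/2$. Comparing with points of the axis $\{x=0\}$ in (3.3) and optimizing gives $|W|\le b|x|$. We claim that equality holds everywhere.

Fix $p=(t,x)$ with $x>0$; the case $x<0$ is the same. For large $n$, let $D_n=B_n\cap\{x>0\}$. Apply Lemma 3.3 to $U$ in $D_n$, and to the reflection of $U$ in $-D_n$. We obtain a curve $(s,\zeta(s))$ through $p$, running from $q^-\in\partial D_n$ to $q^+\in\partial D_n$. Since $\mu_U=0$ in $D_n$, (3.5) shows that $U$ increases along it at the rate $\dot\zeta^2/2$. Hence
$$U(q^+)-U(q^-)=\int\frac{\dot\zeta^2}2\ \ge\ d(q^-,q^+)\ \ge\ U(q^+)-U(q^-).$$
The curve is therefore a segment, say of slope $\sigma$. Along it, $W$ increases at the rate $(\sigma^2+b^2)/2\ge b|\sigma|$.

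If $q^-$ lies on the axis, this gives $W(p)\ge b|x|$. If $q^+$ does, it gives $W(p)\le-b|x|$. If neither happens for any $n$, the slopes tend to $0$, and $W$ increases at the rate $b^2/2$ along the whole line $\mathbb R\times\{x\}$. That contradicts $|W|\le b|x|$, so the claim holds.

By continuity, $W$ is one of $b|x|$, $bx$, $-bx$, $-b|x|$. Only the first has $\theta_0>0$. Thus $w(r\,\cdot)\to b\operatorname{sign}x$ in $L^4_{\rm loc}$ as $r\to0$, which proves the first assertion.

At the points just found, $\theta\,d\mathcal H^1=\frac23(2\rho)^{3/2}dt$. Since $\ell(\Gamma(t_1),\Gamma(t_2))\le\int_{t_1}^{t_2}\rho$, Jensen's inequality gives (3.6). Here and below, (3.6) is only meant for chords contained in $O$, for which $\ell\ge0$. ∎

## 4. Upper bound

### 4.1. Construction of viscous approximations

We treat a local and a periodic situation together.

**(L)** $O$ is convex, $u\in\mathcal S(O)$, and $\Omega\Subset O$ is open.

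**(P)** $u\in\mathcal S(\mathbb R^2)$, $\Omega=(0,1)^2$, and there is $c>0$ such that
$$u(t+n,x+k)=u(t,x)-cn\qquad\text{for all }(n,k)\in\mathbb Z^2. \tag{4.1}$$

**Proposition 4.1.** *In either case there are functions $u_\varepsilon$, with $\partial_tu_\varepsilon,\partial_{xx}u_\varepsilon\in L^2_{\rm loc}$ and $\partial_xu_\varepsilon\in L^4_{\rm loc}$, and a countable union $\mathcal G$ of characteristics, such that $u_\varepsilon\to u$ uniformly on $\Omega$ and*
$$\limsup_{\varepsilon\to0}\frac1{4\varepsilon}\int_\Omega(L_\varepsilon u_\varepsilon)^2\le j^+(\mathcal G)<\infty. \tag{4.2}$$
*In case (P), $u_\varepsilon$ is defined on $\mathbb R^2$ and satisfies (4.1), and $j^+(\mathcal G)$ is computed on the torus.*

*Proof.* In case (L), fix a convex open set $O'$ with $\Omega\Subset O'\Subset O$. All our curves will lie in $\overline{O'}$.

Given $\delta>0$, we construct a finite union $\mathcal G_\delta$ of characteristics and functions $u_\varepsilon$ such that $|u_\varepsilon-u|\le3\delta$ on $\Omega$ for small $\varepsilon$, and such that the upper limit in (4.2) is at most $j^+(\mathcal G_\delta)+\delta$. A diagonal argument with $\mathcal G=\bigcup_n\mathcal G_{1/n}$ then finishes the proof.

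*Step 1: a finite network.* Choose $r\le\delta$ so that $u$ oscillates by at most $\delta$ on subsets of diameter at most $3r$ of $\overline{O'}$, respectively of $\mathbb R^2$. In case (L), also require $3r<\operatorname{dist}(\Omega,\partial O')$. Choose a finite set $Q$ such that for every $(t,x)\in\overline\Omega$ there is $(s,y)\in Q$ with
$$r\le t-s\le2r,\qquad|x-y|\le r. \tag{4.3}$$
In case (L) we can take $Q\subset O'$.

Take the points of $Q$ in turn, skipping any that lies on a curve already drawn. From each, follow a characteristic backward in time. In case (L), stop when it first meets $\partial O'$ or an earlier curve. In case (P), work modulo $\mathbb Z^2$ and stop when it first meets an earlier curve or itself.

We check that stopping occurs in case (P). If a characteristic on an interval $I$ projects injectively to $\mathbb T^2$, then (3.5) and (4.1) give
$$\int_I\frac{\dot\gamma^2}2+c|I|-2\|u+ct\|_\infty\le C_0|I|^{1/3}\mu^+(\mathbb T^2)^{2/3}.$$
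This bounds $|I|$ and $\int_I\dot\gamma^2$, and hence the diameter of the curve. So Lemma 3.3, applied in a large ball, produces a characteristic whose projection meets itself. A first such meeting exists, because the two times involved differ by at least $1$.

Let $\mathcal G_\delta$ be the union of the stopped curves. Cut them at the points of $Q$, at the stopping points, and at finitely many further points. We obtain pairwise disjoint arcs $\alpha$ of diameter at most $r$. Each runs from an initial point $p_\alpha^-$, which is excluded, to a final point $p_\alpha^+$, which is included. In case (P) we lift the arcs to $\mathbb R^2$ with all their translates. By construction:

- every point of $Q$ is the final point of an arc;
- every $p_\alpha^-$ is the final point of an arc $\alpha'$, called the *parent* of $\alpha$, unless we are in case (L) and $p_\alpha^-\in\partial O'$. In that event we call $\alpha$ a *root*.

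Each arc is the parent of a bounded number of arcs.

Write $t_\alpha^\pm$ for the times of $p_\alpha^\pm$, and set $\tau_\alpha=t_\alpha^+-t_\alpha^-$ and $\ell_\alpha=\ell(p_\alpha^-,p_\alpha^+)\ge0$. Let $\sum'$ denote the sum over arcs, taken modulo translations in case (P). By (3.6) and disjointness,
$${\sum_\alpha}'\ \frac23\tau_\alpha(2\ell_\alpha/\tau_\alpha)^{3/2}\le j^+(\mathcal G_\delta). \tag{4.4}$$

*Step 2: a subsolution along each chord.* Let $\varphi$ be the positive Dirichlet eigenfunction of
$$\varphi''+2\operatorname{sech}^2(y)\,\varphi=\beta\varphi\quad\text{on }(-R,R),\qquad\max\varphi=1 .$$
The function $\operatorname{sech}$ is the ground state on $\mathbb R$, with eigenvalue $1$. Hence $\beta\to1$ as $R\to\infty$. Extended by zero, $\varphi$ satisfies $\varphi''\ge(\beta-2\operatorname{sech}^2)\varphi$ in distributions.

For $\kappa>0$, set $\rho_\alpha=\ell_\alpha/\tau_\alpha+\kappa$ and $b_\alpha=\sqrt{2\rho_\alpha/\beta}$. By (4.4), we can fix $\kappa$ small and $R$ large so that
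$${\sum_\alpha}'\ \frac23b_\alpha^3\tau_\alpha\le j^+(\mathcal G_\delta)+\delta. \tag{4.5}$$
From here on, constants may depend on all these choices, but not on $\varepsilon$.

Let $x=x_\alpha(t)$ be the chord from $p_\alpha^-$ to $p_\alpha^+$, and let $\sigma_\alpha$ be its slope. Let $h_\alpha(t)$ be the affine function with
$$h_\alpha(t_\alpha^-)=u(p_\alpha^-)+\kappa\tau_\alpha,\qquad h_\alpha(t_\alpha^+)=u(p_\alpha^+).$$
Its slope is $\sigma_\alpha^2/2-\rho_\alpha$. Set $s_\alpha=t_\alpha^-+\kappa\tau_\alpha/(2\rho_\alpha)\in(t_\alpha^-,t_\alpha^+)$ and $q_\alpha=(s_\alpha,x_\alpha(s_\alpha))$. Then
$$h_\alpha(s_\alpha)=u(p_\alpha^-)+d(p_\alpha^-,q_\alpha)+\kappa\tau_\alpha/2. \tag{4.6}$$

With $\xi=x-x_\alpha(t)$, define
$$Z_\alpha=\varphi\Big(\frac{b_\alpha\xi}{2\varepsilon}\Big)\exp\Big(-\frac{h_\alpha(t)+\sigma_\alpha\xi}{2\varepsilon}\Big),\qquad V_\alpha=b_\alpha^2\operatorname{sech}^2\Big(\frac{b_\alpha\xi}{2\varepsilon}\Big).$$
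Direct differentiation gives
$$(\partial_t-\varepsilon\partial_{xx})Z_\alpha=\frac{2\rho_\alpha\varphi-b_\alpha^2\varphi''}{4\varepsilon}\exp\Big(-\frac{h_\alpha+\sigma_\alpha\xi}{2\varepsilon}\Big)\le\frac{V_\alpha}{2\varepsilon}Z_\alpha. \tag{4.7}$$
Put $Y_\alpha=Z_\alpha\mathbf 1_{\{s_\alpha<t<t_\alpha^+\}}$ and $S_\alpha=V_\alpha Y_\alpha/(2\varepsilon)$.

Let $G(t,x)=(4\pi\varepsilon t)^{-1/2}e^{-x^2/4\varepsilon t}\mathbf 1_{\{t>0\}}$ be the heat kernel. Let $A_\alpha$ be the heat evolution of $Z_\alpha(s_\alpha,\cdot)$ started at time $s_\alpha$. Let $B_\alpha$ be that of $Z_\alpha(t_\alpha^+,\cdot)$ started at time $t_\alpha^+$. Both are zero before their starting times. Since $Y_\alpha$ has compact support, (4.7) and Duhamel's formula give
$$Y_\alpha+B_\alpha\le G*S_\alpha+A_\alpha\qquad\text{a.e.} \tag{4.8}$$

*Step 3: summation.* The function $Z_\alpha(t_\alpha^+,\cdot)$ is supported within $O(\varepsilon)$ of $x_\alpha(t_\alpha^+)$, and its integral is at least $C^{-1}\varepsilon e^{-u(p_\alpha^+)/2\varepsilon}$. Therefore
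$$B_\alpha(p)\ge C^{-1}\sqrt\varepsilon\,\exp\Big(-\frac{u(p_\alpha^+)+d(p_\alpha^+,p)}{2\varepsilon}\Big), \tag{4.9}$$
uniformly for $p-p_\alpha^+$ in any fixed compact subset of $\{t>0\}$.

Suppose $\alpha$ has parent $\alpha'$. Comparing (4.6) with (4.9) for $\alpha'$, we find
$$Z_\alpha(s_\alpha,\cdot)\le C\varepsilon^{-1/2}e^{-\kappa\tau_\alpha/4\varepsilon}B_{\alpha'}(s_\alpha,\cdot).$$
By the semigroup property, the same inequality holds between $A_\alpha$ and $B_{\alpha'}$. Thus, for small $\varepsilon$,
$$\sum_{\alpha\text{ not a root}}A_\alpha\le\frac12\sum_\alpha B_\alpha .$$
In case (P) these series converge. Indeed, translating an arc by $(n,k)$ translates its functions and multiplies them by $e^{cn/2\varepsilon}$. At a given time only values of $n$ bounded from above contribute, and the decay in $k$ is Gaussian.

Now define
$$S=\sum_\alpha S_\alpha,\qquad Z=G*S+\sum_{\alpha\text{ a root}}A_\alpha,\qquad u_\varepsilon=-2\varepsilon\log Z .$$
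Summing (4.8) gives
$$Z\ge\sum_\alpha Y_\alpha+\frac12\sum_\alpha B_\alpha\qquad\text{a.e.} \tag{4.10}$$
In case (P), $Z(t+n,x+k)=e^{cn/2\varepsilon}Z(t,x)$, so $u_\varepsilon$ satisfies (4.1).

*Step 4: uniform closeness.* Given $p\in\overline\Omega$, choose $q\in Q$ as in (4.3). Then $q$ is the final point of an arc, and $u(q)+d(q,p)\le u(p)+3\delta/2$. By (4.9) and (4.10), $u_\varepsilon\le u+2\delta$ on $\Omega$ for small $\varepsilon$.

For the opposite bound, note that $h_\alpha\ge\min\{u(p_\alpha^-),u(p_\alpha^+)\}$ on $[t_\alpha^-,t_\alpha^+]$. So for small $\varepsilon$, the support of $Y_\alpha$ lies in the domain of $u$, and $Z_\alpha\le e^{-(u-2\delta)/2\varepsilon}$ there. Let $q=(s,y)$ lie in this support and let $p=(t,x)\in\overline\Omega$ with $s<t$. By convexity of the domain, $\ell(q,p)\ge0$. Hence, for $\varepsilon\le1/2$,
$$G(p-q)Z_\alpha(q)\le\frac{e^{-\ell(q,p)}}{\sqrt{4\pi\varepsilon(t-s)}}\,e^{-(u(p)-2\delta)/2\varepsilon}.$$

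The integral of $(t-s)^{-1/2}e^{-\ell(q,p)}$ over $q\in\operatorname{supp}S\cap\{s<t\}$ is bounded uniformly in $p$ and $\varepsilon$. In case (L) this is because the support is bounded. In case (P) it follows from $\ell(q,p)\ge c(t-s)+d(q,p)-C$. For a root we have $|p-q|\ge r$ and $\ell\ge d-C$, so the same expression is bounded pointwise. Since the supports of the $Y_\alpha$ have bounded overlap, we conclude that
$$Z\le C\varepsilon^{-3/2}e^{-(u-2\delta)/2\varepsilon}\qquad\text{on }\overline\Omega .$$
Thus $u_\varepsilon\ge u-3\delta$ for small $\varepsilon$.

*Step 5: the cost.* We have $Z_t-\varepsilon Z_{xx}=S$ in $\Omega$, and in all of $\mathbb R^2$ in case (P). As $S$ is locally bounded, parabolic regularity shows that $Z$ is continuous and that $Z_t,Z_x,Z_{xx}\in L^q_{\rm loc}$ for all $q<\infty$. By Step 4, $Z$ is locally bounded away from zero. So $u_\varepsilon$ has the stated regularity, and
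$$L_\varepsilon u_\varepsilon=-\frac{2\varepsilon S}Z=-\sum_\alpha V_\alpha\frac{Y_\alpha}Z .$$
By (4.10), the weights $Y_\alpha/Z$ have sum at most $1$. Hence, even where chords overlap,
$$(L_\varepsilon u_\varepsilon)^2\le\sum_\alpha V_\alpha^2\,\mathbf 1_{\{s_\alpha<t<t_\alpha^+\}}.$$
Since $\int_{\mathbb R}\operatorname{sech}^4=4/3$, we have $\frac1{4\varepsilon}\int_{\mathbb R}V_\alpha^2\,dx=\frac23b_\alpha^3$. Integrating over $\Omega$ and using (4.5) completes the proof. ∎

### 4.2. Γ-convergence and rectifiability

**Theorem 4.2.** *For every $w\in\mathcal A_0$ there are smooth $w_\varepsilon$ such that $w_\varepsilon\to w$ in $L^5(\mathbb T^2)$ and $\mathcal E_\varepsilon(w_\varepsilon)\to\mathcal E_0(w)$. Consequently, $\mathcal E_\varepsilon$ Γ-converges to $\mathcal E_0$ in $L^p(\mathbb T^2)$ for every $1\le p\le5$.*

*Proof.* We may assume $w\ne0$. Since $\eta_w=0$, there is $u\in\mathcal S(\mathbb R^2)$ with $u_x=w$ and $u_t=-w^2/2$. Because $w$ has vanishing mean in $x$, (4.1) holds with $c=\frac12\int_{\mathbb T^2}w^2>0$.

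Take $u_\varepsilon$ from Proposition 4.1 and let $w_\varepsilon=\partial_xu_\varepsilon$. This function is periodic with vanishing mean in $x$. By Lemma 2.5(b), it converges to $w$ in $L^4$.

The function $f$ in (2.1) is obtained from $\partial_tu_\varepsilon+w_\varepsilon^2/2$ by subtracting its mean in $x$, which does not increase the $L^2$ norm. Both $m_\varepsilon$ and $\mu$ are divergences of periodic fields, so they have total mass zero. By (2.8), (4.2) and (3.2),
$$\limsup_{\varepsilon\to0}\mathcal E_\varepsilon(w_\varepsilon)\le\limsup_{\varepsilon\to0}\frac1{2\varepsilon}\int_{\mathbb T^2}(L_\varepsilon u_\varepsilon)^2\le2\mu^+(\mathbb T^2)=|\mu|(\mathbb T^2)=\mathcal E_0(w).$$
Theorem 3.1 gives the reverse inequality, as well as $w\in L^5$. By Lemma 2.2, we may replace $w_\varepsilon$ by smooth functions.

It remains to prove convergence in $L^5$. For $K\in2^{\mathbb N}$, choose $\Phi_K\in C^2$ equal to $v^2/2$ on $[-K/4,K/4]$, with $0\le\Phi_K''\le\mathbf 1_{[-K/2,K/2]}$. As $K\to\infty$, $\mu_{\Phi_K}\to\mu$ in distributions. By (3.1), convergence of the energies, and lower semicontinuity of the total variation,
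$$\limsup_{K\to\infty}\,\limsup_{\varepsilon\to0}\int_{\{|w_\varepsilon|>K/2\}}e_\varepsilon\le|\mu|(\mathbb T^2)-\liminf_{K\to\infty}|\mu_{\Phi_K}|(\mathbb T^2)\le0 .$$
Now apply (2.5) to $w_\varepsilon$. The factor $M$ is bounded by (2.3). The first term in parentheses is at most $2\big(\mathcal E_\varepsilon(w_\varepsilon)\int_{A_K}e_\varepsilon\big)^{1/2}$, and the second is at most $4K^{-2}\|w_\varepsilon\|_5^5$. So $|w_\varepsilon|^5$ is uniformly integrable along every sequence $\varepsilon\to0$, and $w_\varepsilon\to w$ in $L^5$. ∎

Applying (2.2), (2.7) and (3.1) to a recovery sequence shows that one entropy controls all the others.

**Corollary 4.3.** *Every $w\in\mathcal A_0$ satisfies (2.2) and (2.7) with $\mathcal E_0$ in place of $\mathcal E_\varepsilon$. For every entropy pair, $|\mu_\Phi|(\mathbb T^2)\le\|\Phi''\|_\infty\,\mathcal E_0(w)$.*

The recovery sequence pays only for jumps on countably many curves. Lower semicontinuity then leaves no room for any other entropy production.

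**Theorem 4.4.** *Let $w\in L^4_{\rm loc}$ solve $\eta_w=0$ in an open subset of $\mathbb R^2$, and suppose that $\operatorname{div}\Sigma(w)$ is a locally finite measure. Then $J_w$ is countably $\mathcal H^1$-rectifiable, and*
$$|\operatorname{div}\Sigma(w)|=\frac{|w^+-w^-|^3}{12\sqrt{1+\frac14(w^++w^-)^2}}\ \mathcal H^1\llcorner J_w .$$
*In particular, $\mathcal E_0(w)$ equals (1.3) for every $w\in\mathcal A_0$.*

*Proof.* Let $O$ be a ball compactly contained in the domain, and write $w=u_x$ with $u\in\mathcal S(O)$. For $\Omega\Subset O$, take $u_\varepsilon$ and $\mathcal G\subset O$ from Proposition 4.1. By Lemma 2.5(b) and (2.8),
$$\mu^+(\Omega)\le\liminf_{\varepsilon\to0}\int_\Omega m_\varepsilon^+\le\limsup_{\varepsilon\to0}\frac1{4\varepsilon}\int_\Omega(L_\varepsilon u_\varepsilon)^2\le j^+(\mathcal G).$$
Exhausting $O$, we find a countable union $\mathcal G^+\subset O$ of $H^1$ graphs with $\mu^+(O)\le j^+(\mathcal G^+)$. Together with (3.2), this gives $\mu^+=j^+=j^+\llcorner\mathcal G^+$ in $O$.

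By reflection, the same holds for $\mu^-$ and $j^-$ with another such set $\mathcal G^-$. Since $\theta\ne0$ on $J_w$, the set $\mathcal G^+\cup\mathcal G^-$ covers $\mathcal H^1$-almost all of $J_w\cap O$. ∎

We end with the energy (1.2). For $u\in H^1(\Omega)$, set $E_0(u)=|\mu_u|(\Omega)$ if $u\in\mathcal S(\Omega)$, and $E_0(u)=+\infty$ otherwise. By Theorem 4.4, $E_0$ is given on $\mathcal S(\Omega)$ by (1.3) with $w=\partial_1u$.

**Theorem 4.5.** *Let $\Omega\subset\mathbb R^2$ be bounded and open.*

(i) *If $\varepsilon_n\to0$ and $u_n\rightharpoonup u$ weakly in $H^1(\Omega)$, then $E_0(u)\le\liminf_nE_{\varepsilon_n}(u_n)$.*

(ii) *If $\Omega$ is convex, then for every $u\in H^1(\Omega)$ there are $u_\varepsilon\to u$ strongly in $H^1(\Omega)$ with $E_\varepsilon(u_\varepsilon)\to E_0(u)$.*

*Proof.* (i) We may assume that the energies converge to a finite limit. Then $w_n^2=2(f_n-\partial_tu_n)$ is bounded in $L^2$, so $u_n$ is locally uniformly bounded by the Hölder estimate of Section 2.3. By (2.8), $(L_{\varepsilon_n}u_n)^2/\varepsilon_n\le4e_{\varepsilon_n}$ and $|m_n|\le e_{\varepsilon_n}$. The claim follows from Lemma 2.5(b).

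(ii) By (i), we may assume $E_0(u)<\infty$, and we need only bound the upper limit. Translate so that $0\in\Omega$. For $\lambda>1$, let $O=\lambda\Omega$ and $u^\lambda(p)=\lambda u(p/\lambda)$. Then $\Omega\Subset O$, $u^\lambda\in\mathcal S(O)$, and $\mu=\mu_{u^\lambda}$ satisfies $|\mu|(O)=\lambda E_0(u)$.

Take $\phi\in C_c^\infty(O)$ with $\mathbf 1_\Omega\le\phi\le1$, and apply Proposition 4.1 to $u^\lambda$ on a neighborhood of $\operatorname{supp}\phi$. By Lemma 2.5(b), $u_\varepsilon\to u^\lambda$ in $H^1(\Omega)$ and $\int\phi\,m_\varepsilon\to\int\phi\,d\mu$. By (2.8) and (4.2),
$$\limsup_{\varepsilon\to0}E_\varepsilon(u_\varepsilon)\le\limsup_{\varepsilon\to0}\int\phi\,e_\varepsilon\le2\mu^+(O)-\int\phi\,d\mu .$$
As $\phi\uparrow1$ in $O$, the right side tends to $|\mu|(O)=\lambda E_0(u)$. Finally, $u^\lambda\to u$ in $H^1(\Omega)$ as $\lambda\downarrow1$, and a diagonal argument concludes the proof. ∎

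**Remark 4.6.** Convexity enters in the dilation above and in Step 4 of Proposition 4.1. We do not prove the upper bound for (1.2) on nonconvex domains or with prescribed boundary values.
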